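\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newcommand{\para}{\subsubsection{}}
\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\DM}{\on{DM}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Eis}{\on{Eis}}
\newcommand{\CT}{\on{CT}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Frob}{\on{Frob}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\tr}{\on{tr}}
\newcommand{\ev}{\on{ev}}
\newcommand{\Wh}{\on{Wh}}
\newcommand{\Av}{\on{Av}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\eis}{\mathrm{eis}}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathscr H}
\newcommand{\Sg}{\mathfrak S}
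\newcommand{\tw}[1]{\langle #1\rangle}

\title[Chow motives for cusp forms over function fields]{Finite-dimensional Chow motives for cuspidal automorphic forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible $\ell$-adic Galois representation of a global function field, of any rank, with determinant of finite order and finite local monodromy, is the realization of a Chow motive which is finite-dimensional in the sense of Kimura and O'Sullivan. We obtain this motive from a direct summand of the motive of a stack of $GL_n$-shtukas. The main tool is a Rankin--Selberg identity for motivic sheaves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fix a finite field $k=\mathbb F_q$ and a curve $X$ of genus $g$ over $k$, assumed projective, smooth and geometrically connected. Put $K=k(X)$. Motives have coefficients in $\Lambda=\overline{\mathbb Q}$, which we embed in $\mathbb C$ and in $\overline{\mathbb Q}_\ell$ for a prime $\ell\nmid q$.

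Let $\sigma$ be an irreducible $\ell$-adic representation of $\on{Gal}(\overline K/K)$ of rank $n$, unramified almost everywhere, with determinant of finite order. By L.~Lafforgue \cite{LL}, it is the representation $\sigma_\pi$ attached to a cuspidal automorphic representation $\pi$ of $GL_n$, and $\sigma\boxtimes\sigma^\vee$ is a subquotient of the cohomology of a stack of shtukas. One expects more. First, $\sigma$ should be cut out of a smooth projective variety by a correspondence which is idempotent modulo rational equivalence. Second, by the conjecture of Kimura and O'Sullivan \cite{Ki,AK}, the resulting Chow motive should be finite-dimensional.

Both statements hold when $\sigma$ is cut out of an abelian variety, as happens in rank two for the representations found in Drinfeld modular curves \cite{Dr}. In higher rank, Richarz and Scholbach \cite{RS} have constructed motives of stacks of shtukas. To our knowledge, the literature contains no decomposition of these motives under the Hecke algebra. We prove:

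\begin{thmintro}\label{thm1}
Suppose that every inertia group has finite image under $\sigma$. Then there is a Chow motive $M_\sigma$ over $K$ whose $\ell$-adic realization is $\sigma$, and such that $\bigwedge^{n+1}M_\sigma=0$.
\end{thmintro}

The rank, the characteristic and the wild ramification are arbitrary. In automorphic terms, the hypothesis says that every local component of $\pi$ is induced from supercuspidal representations. We do not treat nontrivial unipotent local monodromy.

\medskip

Theorem \ref{thm1} follows from a statement on shtukas without level structure. Fix a divisor $a$ of positive degree, and let $\Xi=\mathbb Z$ act on $\Bun_n$ by tensoring with $\mc O(a)$. For a finite set $I$ and a representation $W$ of $GL_n^I$, let $M(W)$ be the motive with compact support, relative to $X^I$, of the stack of shtukas of type $W$ modulo $\Xi$. The unramified Hecke algebra $\HH$ acts on it through V.~Lafforgue's operators $S_{V,u}$ (see \ref{hecke}). We call $W$ \emph{balanced} if the diagonal scalars act trivially on it.

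\begin{thmintro}\label{thm2}
Let $n\ge2$ and let $\pi$ be an everywhere unramified cuspidal representation of $GL_n$, trivial on $\Xi$, such that $\sigma_\pi$ is geometrically irreducible. There is $T\in\HH$ with $\pi(T)=1$ such that, for every balanced $W$,
\[M(W)=M_\pi(W)\oplus M'(W),\]
where $\HH$ acts on $M_\pi(W)$ through $\pi$ and $T$ is nilpotent on $M'(W)$. The summand $M_\pi(W)$ is a dualizable Chow motive over $X^I$, its realization is $W(\sigma_\pi)$, and $\bigwedge^{\dim W+1}M_\pi(W)=0$.
\end{thmintro}

In $\ell$-adic cohomology, results of this kind \cite{LL,VL,LZ,X1} rest on
\begin{enumerate}
\item finiteness of cohomology, to decompose under $\HH$;
\item Drinfeld's lemma, to separate the legs;
\item Jordan--H\"older series, to discard the contribution of lower ranks.
\end{enumerate}
None of these is available modulo rational equivalence. Instead,
\begin{enumerate}[label=(\arabic*$'$)]
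\item we show that a Whittaker series with values in the endomorphisms of the cuspidal quotient of $M$ is automorphic (Proposition \ref{aut});
\item we use a Rankin--Selberg identity (Proposition \ref{RS}) to move legs from one copy of this quotient to another;
\item we separate the lower ranks by the degrees of their Frobenius eigenvalues as algebraic numbers, after twisting by a suitable character (Proposition \ref{eis}).
\end{enumerate}

Section 1 sets up the formalism, following V.~Lafforgue \cite{VL}. Section 2 reduces Theorem \ref{thm2} to four statements. In Section 3 we prove the Rankin--Selberg identity. Its $\ell$-adic form, for Laumon's sheaves \cite{La}, is due to Lysenko \cite{Ly}, and for unequal ranks it is close to the vanishing conjecture of \cite{FGV}. Our proof uses commutation relations between correspondences, in the manner of Nakajima \cite{Na}. Section 4 treats the Eisenstein part. In Section 5 we construct the twisting character and prove Theorem \ref{thm1}.

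\section{Reminder of motives of stacks of shtukas}

\subsection{Conventions}

\para For an Artin stack $Y$ locally of finite type over $k$, let $\DM(Y)$ be the presentable stable category of \'etale motives on $Y$. We use its six operations, fundamental classes and $\ell$-adic realization \cite{Ay,CD,Kh}. Vanishing can be tested at geometric points. A Chow motive is a compact object of weight zero \cite{Bo}. We write $P\tw i=P(i)[2i]$, and $\approx$ for an isomorphism up to such a twist. The sign $\int$ denotes direct image with compact support.

An object is \emph{built from} a family if it lies in the localizing subcategory generated by the twists of the family. If $Y$ is stratified by a well-ordered set, with open initial segments, then $\one_Y$ is built from the strata. If $f$ is a torsor under a split torus, then $f_!\one$ is built from $\one$. An \emph{affine fibration} is a composite $f$ of torsors under vector bundle stacks. It satisfies $f_!\one\approx\one$.

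\para A kernel $\mc K\in\DM(Y\times Z)$ acts by $(\mc K\mc F)(y)=\int_z\mc K(y,z)\otimes\mc F(z)$. Objects and kernels may always depend on further parameters. If $Y,Y'$ are smooth and map to $Z$, a cycle on $Y\times_ZY'$ with support proper over $Y$ defines, up to a twist, a morphism $\int_Y\mc F\to\int_{Y'}\mc F$ natural in $\mc F\in\DM(Z)$. These morphisms compose as correspondences do.

\para Pullback by the absolute Frobenius is canonically the identity of $\DM(Y)$. In particular a motive $P$ over a finite field has a natural automorphism $\Frob$. Let $\Sigma\subset\Lambda$ satisfy $q\Sigma=\Sigma$. We say that $P$ has \emph{spectrum in $\Sigma$} if every morphism from a compact object to $P$ is killed by a nonzero polynomial in $\Frob$ with roots in $\Sigma$. This property passes to objects built from objects having it.

For a kernel on $Y\times Y$ put $\Tr(\mc K)=\int_y\mc K(y,\Frob y)$. Let $\mc K,\mc K'$ be composable in both orders, with parameters $t,t'$. The identity $\mc K(y,z,t)=\mc K(\Frob y,\Frob z,\Frob t)$ gives the \emph{rotation}
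\begin{equation}\label{rot}
\Tr(\mc K\circ\mc K')(t,t')\cong\Tr(\mc K'\circ\mc K)(\Frob t,t').
\end{equation}

\para Let $\varphi$ be an endomorphism in a rigid $\Lambda$-linear tensor category and $h_j=\tr(\Sym^j\varphi)$. Taking the partial trace over $d-1$ factors gives
\begin{equation}\label{CH}
\Sym^d\varphi=0\quad\Longrightarrow\quad\textstyle\sum_{i=1}^dh_{d-i}\varphi^i=0.
\end{equation}
An object is \emph{even} (resp. \emph{odd}) if some exterior (resp. symmetric) power of it vanishes. An even object of dimension $n$ is killed by $\bigwedge^{n+1}$, its $n$-th exterior power is invertible, and its endomorphisms satisfy the Cayley--Hamilton theorem \cite{AK}.

\subsection{Hecke kernels}

Write $\mc E\subset_x\mc E'$ for an inclusion of vector bundles of rank $n$ whose cokernel has length one at $x$. Put
\[(E_x\mc F)(\mc E)=\int_{\mc E\subset_x\mc E'}\mc F(\mc E'),\qquad (E^\vee_x\mc F)(\mc E)=\int_{\mc E'\subset_x\mc E}\mc F(\mc E')\tw{n-1}.\]
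The following is a form of the motivic Satake equivalence \cite{RS,CHS}.

\begin{lem}\label{satake}
There are kernels $H_W$ with parameters in $X^I$, functorial in $W\in\on{Rep}(GL_n^I)$ and compatible with fusion and composition, such that the standard representation and its dual give $E$ and $E^\vee$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $(\bigwedge^nE_x)\mc F\approx\mc F(\,\cdot\otimes\mc O(x))$, and its inclusion in $E_x^{\otimes n}$ is given by the class of the variety of complete flags in $\mc E(x)/\mc E$;
\item the $\Sg_d$-invariants of $E^{\boxtimes d}$, over $X^{(d)}$, are given by the unit on the stack of inclusions of colength $d$.
\end{enumerate}
\end{lem}

\begin{proof}
A word in $E,E^\vee$ is a twist of the direct image of the unit on a smooth stack of chains of modifications. This stack is proper and small over the Hecke stack of its two ends, and it remains semismall over every diagonal of $X^I$. So, over the Hecke stack, the morphisms between two words are the cycles of top dimension on a fibre product, and realization is faithful on them. The commutativity constraints are the closures of the graphs of the evident isomorphisms over distinct legs. The unit and counit of duality are fundamental classes up to sign. These cycles therefore satisfy the same relations as in the $\ell$-adic Satake equivalence, and (i), (ii) hold as they do there. General $W$ are obtained by taking sums and summands.
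\end{proof}

We also write $E$ for the standard representation. For $G=\prod_{i=1}^sGL_{n_i}$, we write $E_i$ for that of the $i$-th factor.

\subsection{Cuspidal and Eisenstein parts}

\para\label{proj} The stack of exact sequences $0\to\mc A\to\mc E\to\mc B\to0$ of vector bundles, with $\mc A,\mc B\ne0$, has projections $\mathsf p$ to $\mc E$ and $\mathsf q$ to $(\mc A,\mc B)$. Put $\Eis=\mathsf p_!\mathsf q^*$ and $\CT=\mathsf q_!\mathsf p^*$. We use the same notation for the stacks $\Coh_0^t$ of torsion sheaves of length $t$.

In both cases, \emph{the right adjoint of $\Eis$ is $\CT$ with the two factors exchanged}, up to a twist. This is the second adjointness of Drinfeld and Gaitsgory \cite[\S4]{DG}. They deduce it from Braden's theorem for schemes, by writing the stack locally as a quotient. The deduction is valid in any sheaf theory in which Braden's theorem holds (see also \cite[Appendix A]{KPS}), and it holds in $\DM$ by \cite[\S2]{CHS}.

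An object is \emph{cuspidal} if every $\CT$ kills it. It is \emph{Eisenstein} if it is built from the images of the functors $\Eis$. Take the cone of the sum of the counits with target $\mc F$, iterate, and pass to the colimit. Since $\CT$ preserves colimits, we get the triangle
\[\mc F^{\eis}\to\mc F\to\mc F^{\cusp}\]
of a semiorthogonal decomposition. It commutes with $f^*$, $f_!$ and tensor products in the parameters. By construction, $\mc F^{\eis}$ is built from the images of $\mc F$ under nonempty products of functors $\Eis\circ\text{(exchange)}\circ\CT$. On $\Bun_G$ we take the cuspidal part in each factor.

\begin{lem}\label{HCT}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\CT\circ E^{\boxtimes d}$ has a finite $\Sg_d$-stable filtration whose graded pieces are twists of $\on{Ind}_{\Sg_i\times\Sg_{d-i}}^{\Sg_d}(E_1^{\boxtimes i}\boxtimes E_2^{\boxtimes d-i})\circ\CT$. The same holds for $E^\vee$, and for $\Eis$ with the order of composition reversed. In particular $H_W$ preserves cuspidal objects and Eisenstein objects.
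\item A cuspidal object vanishes at any bundle two of whose consecutive Harder--Narasimhan slopes differ by more than $\max(0,2g-2)$. So, in each degree, all cuspidal objects are extended by zero from a fixed open substack of finite type.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Given $\mc A\subset\mc E\subset_x\mc E'$, let $\mc A'$ be the saturation of $\mc A$ in $\mc E'$ and $\mc B'=\mc E'/\mc A'$. If $\mc A'=\mc A$, then $\mc E$ is determined by $\mc E'$ and $\mc B\subset_x\mc B'$. Otherwise, for fixed $\mc E'$ and $\mc A\subset_x\mc A'$, it ranges over a torsor under $\Hom(\mc B,\mc A'/\mc A)$. For $d$ legs, stratify by the length $i$ of $\mc A'/\mc A$. The $i$-th stratum gives an iterated extension of $\binom di$ words, all with the same twist. The extension splits, as there is no $\on{Ext}^1$ between objects of weight zero. By smallness, the action of $\Sg_d$ is determined over distinct legs, where it is the induced one. The other cases follow by dualizing the bundles and by transposition.

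(ii) Such a bundle is $\mc A\oplus\mc B$ with $\on{Ext}^1(\mc B,\mc A)=0$, so $\CT\mc F(\mc A,\mc B)\approx\mc F(\mc A\oplus\mc B)$.
\end{proof}

\subsection{Systems}

\para A \emph{system} for $G$ over $k$ is a family of motives $N(W)\in\DM(X^I)$, functorial in $W\in\on{Rep}(G^I)$ and compatible with fusion, with commuting partial Frobenius isomorphisms. These must be compatible with functoriality and fusion, and their product must be the canonical isomorphism. This is the structure of \cite[\S4]{VL}. We need it only in homotopy categories.

Let $\Xi$ act on each factor of $\Bun_G$. Taking traces on $\Bun_G/\Xi^s$, we get a triangle of systems
\[M^{\eis}(W)=\Tr(H_W^{\eis})\ \to\ M(W)=\Tr(H_W)\ \to\ M^{\cusp}(W)=\Tr(H_W^{\cusp}),\]
where the parts are taken in the first variable. Indeed, by \ref{proj} and Lemma \ref{HCT}, taking these parts commutes with composing with a Hecke kernel on either side. So \eqref{rot} gives the partial Frobenius isomorphisms. Their product is the rotation of the whole kernel, because rotating $H_\one^{\cusp}$ or $H_\one^{\eis}$ is the identity, by naturality with respect to $H_\one^{\eis}\to H_\one\to H_\one^{\cusp}$. By base change, $M(W)$ is the motive of the introduction. For $I=\emptyset$ it is the constant motive $C_c(\Bun_G(k)/\Xi^s,\Lambda)$.

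More generally, let $w$ permute factors of equal rank, and put $M_w^{\cusp}(W)=\Tr((H_W\circ w)^{\cusp})$. Rotating a leg now also applies $w$ to it. If $w^r=1$, the $r$-th powers of the rotations make $M_w^{\cusp}$ a system over $\mathbb F_{q^r}$.

\para For a constructible motive $\mc A$ on $X^J$ and $W'\in\on{Rep}(G^J)$, the \emph{symbol} $A=\int_{X^J}\mc A\otimes W'$ denotes both the kernel $\int_{X^J}\mc A\otimes H_{W'}$ and the operation on systems
\[(N\otimes A)(W)=\int_{X^J}\mc A\otimes N(W'\boxtimes W).\]
Put $N(A)=(N\otimes A)(\one)$. Morphisms of the $\mc A$ and of the $W'$, fusion, and integration over a leg carrying the trivial representation give morphisms of systems between the $N\otimes A$. So does the product $F$ of the partial Frobenius isomorphisms in $J$. Two such morphisms commute when they concern disjoint sets of legs, and this property passes to inverses.

We therefore get a tensor category $\mc P(N)$. Its objects are the sums and summands of symbols. Its morphisms are the morphisms of systems generated by the above ones under linear combination, composition, tensor product and inversion of isomorphisms. The automorphism $F$ is natural and monoidal. We may also leave some legs unintegrated, and then speak of $\mc P(N)$ over $X^I$.

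The category $\mc P(N)$ is rigid. The dual of $A$ is $\int\mathbb D\mc A\otimes W'^\vee$, by the K\"unneth formula \cite{JY} and the resulting morphisms $\Delta_*\one\to\mc A\boxtimes\mathbb D\mc A\to\Delta_*\omega$.

\para\label{hecke} For a closed point $u$ and $V\in\on{Rep}(G)$, put $S_{V,u}=(\deg u)^{-1}\tr(F^{\deg u}\mid\int_uV)$. This is additive and multiplicative in $V$, so it defines a homomorphism from $\HH=\bigotimes_u(K_0\on{Rep}(G)\otimes\Lambda)$ to $\End_{\mc P(N)}(\one)$. On $M(\one)$ this is the usual Hecke action \cite[Prop.~6.2]{VL}. With our normalization, $E$ corresponds to $\sigma_\pi$ twisted by a constant $\pm q^{(n-1)/2}$. The twist cancels for balanced $W$. Otherwise it multiplies eigenvalues by elements of $\mathbb Q(\sqrt q)$, and we leave it out of the notation.

\begin{lem}\label{lef}
Let $A=\int_{X^J}\mc A\otimes W$, and let $\mc A$ and $W$ be equivariant under a permutation $\tau$ of $J$. For $i\ge1$,
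\[\tr(F^i\tau\mid A)=\sum_x\tr(\Frob^i\tau\mid\mc A_x)\,\tr(F^i\tau\mid W_x),\]
where $x$ runs over the fixed points of $\Frob^i\tau$. Thus this trace comes from $\HH$, by the same formula as for a local system.
\end{lem}

\begin{proof}
Let $\Gamma$ be the graph of $\Frob^i\tau$. The trace is the composite of creation along $\Delta$, of the morphism $\Delta_*\one\to\mc A\boxtimes\mathbb D\mc A\to\Gamma_*\omega$ tensored with $W\boxtimes W^\vee$, and of $F^i\tau$ followed by annihilation. The middle morphism is the sum, over $x\in\Delta\cap\Gamma$, of the canonical morphisms through the point $x$ multiplied by the local terms. These are elements of $\Lambda$, so they can be computed in the realization. There they equal the naive local terms, because the correspondence is contracting \cite{Va}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\subsection{Strategy of the proof}

\para For $G=GL_n\times GL_m$ put $L=L_{12}=\int_XE_1\otimes E_2^\vee$ and $S^d=\Sym^dL$. Suppose that $m=n$, and let $y\neq v$ be rational points of $X$. We have the Gysin and restriction morphisms
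\[\gamma_y:(E_1\otimes E_2^\vee)_y\tw{-1}\to L,\qquad\rho_v:L\to(E_1\otimes E_2^\vee)_v.\]
Put $D=(\det E_1\otimes\det E_2^\vee)_y\tw{-n}$ and $D'=(\det E_1\otimes\det E_2^\vee)_v$. The determinant gives morphisms $D\to S^n$ and $S^n\to D'$. Let $\delta$ be multiplication in $\Sym L$ by the first, and let $\delta^*$ be the differential operator with constant coefficients defined by the second. They commute, since $\rho_v\gamma_y=0$. So we have a complex
\begin{equation}\label{cx}
0\to D\otimes S^{d-n}\xrightarrow{(\delta,\delta^*)}S^d\oplus(D\otimes D'\otimes S^{d-2n})\xrightarrow{\delta^*-\delta}D'\otimes S^{d-n}\to0.
\end{equation}
Let $Z$ be the centre of $G$, and put $(\Av\mc G)(b)=\int_{z\in BZ}\mc G(b\otimes z)$.

Fix a prime $\nu\ge5$ not dividing $q$. A \emph{Kummer sheaf} $\chi$, over a finite field containing $\mu_\nu$, will mean the extension by zero of the rank one motive of order $\nu$ attached to a nonconstant function $f$ whose zeros and poles have orders prime to $\nu$. It is a Chow motive over the curve. Let $c(\chi)$ be $2g-2$ plus the number of geometric points where $\chi$ ramifies.

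\begin{prop}\label{RS}
For $d$ large enough:
\begin{enumerate}[label=(\roman*)]
\item if $m\ne n$, then $S^d$ kills all cuspidal objects;
\item if $m=n$, then $S^d$ kills the external product of an Eisenstein object and a cuspidal object;
\item if $m=n$ and $\mc G$ is cuspidal, then \eqref{cx} applied to $\Av\mc G$ is split exact;
\item for a given Kummer sheaf $\chi$, the kernels $\Sym^d\int_X\chi\otimes E$ and $\Sym^d\int_X\chi\otimes E^\vee$ kill all cuspidal objects on $\Bun_n$.
\end{enumerate}
\end{prop}

\begin{prop}\label{aut}
View $M_w^{\cusp}$ as a system over $k'=\mathbb F_{q^r}$, where $w^r=1$. The Hecke algebra of $X_{k'}$ acts on it through its action on the cusp forms on $\Bun_G(k')/\Xi^s$.
\end{prop}

So $M_w^{\cusp}$ is a finite sum of \emph{eigensystems}, on each of which the Hecke algebra acts by the character of a cuspidal representation. For $G=GL_n$ and $r=1$, we define $M_\pi$ to be the eigensystem of $\pi$.

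\begin{prop}\label{eis}
Let $G=GL_n$. There are a finite extension $k'$ of $k$, a point $v\in X(k')$ and a number field $\Lambda_0$ with the following property. Let $\chi$ be a Kummer sheaf over a finite extension of $k'$. Let $A=(\int_X\chi\otimes E)\otimes E_v^\vee$, and let $\Sigma$ be the set of numbers of degree at most $(n-1)c(\chi)$ over $\Lambda_0$. Then $M^{\eis}(A)$ has spectrum in $\Sigma$, and there is a morphism from a compact object to $M(A)$ whose cone has spectrum in $\Sigma$.
\end{prop}

\begin{lem}\label{twist}
Let $\sigma_1,\dots,\sigma_t$ be geometrically irreducible $\ell$-adic representations of $\on{Gal}(\overline K/K)$, unramified almost everywhere, of rank at least $2$, with determinants of finite order, and pairwise geometrically nonisomorphic. Let $k'/k$ be finite and let $\Lambda_0$ be a large enough number field. There is a Kummer sheaf $\chi$ over a finite extension of $k'$, unramified at any prescribed finite set of places, such that the polynomials $L(\sigma_i\otimes\chi,t)$ are irreducible over $\Lambda_0$ and pairwise distinct.
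\end{lem}

Propositions \ref{RS} and \ref{aut} are proved in Section 3, Proposition \ref{eis} in Section 4, and Lemma \ref{twist} in Section 5. We admit them in the rest of this section. Subsections 2.2 and 2.3 use only the first two.

\subsection{Algebraicity of the partial Frobenius morphisms}

\begin{lem}\label{split}
For two factors of $G$ of equal rank and $d$ large, \eqref{cx} gives a split exact complex on every value of $M_w^{\cusp}$.
\end{lem}

\begin{proof}
Let $\mc K$ be a term of \eqref{cx} applied to $(H_W\circ w)^{\cusp}$. By Proposition \ref{RS}(iii), it is enough to show that a twist of $\Tr\mc K$ is a summand of $\Tr\Av\mc K$, compatibly with the differentials. Hecke kernels, their morphisms and their cuspidal parts are equivariant under the diagonal action of $BZ$. So $\mc K(b\otimes z,b'\otimes wz)\cong\mc K(b,b')$. Put $t(z)=\int_b\mc K(b\otimes z,\Frob b)$. The substitution $b\mapsto b\otimes z$ shows that the pullback of $t$ by the Lang isogeny $z\mapsto(w^{-1}z)^q/z$ is constant, with value $\Tr\mc K$. This isogeny makes $BZ$ a gerbe over itself under a finite group. Hence $\Tr\Av\mc K=\int_{BZ}t\cong\Tr\mc K\otimes\int_{BZ}\one$, and $\int_{BZ}\one$ is a nonempty sum of twists of $\one$.
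\end{proof}

\begin{lem}\label{alg}
Let $N$ be the eigensystem of $(\pi_1,\dots,\pi_s)$ in $M_w^{\cusp}$, over a field on which $X$ has two rational points. In $\mc P(N)$, the automorphism $F$ of each of the following objects is killed by a nonzero polynomial over $\Lambda$:
\begin{enumerate}[label=(\roman*)]
\item $V_x$, for a rational point $x$, the roots being the eigenvalues on $V$ of the Satake parameter;
\item $\int_X\chi\otimes E_i$, the roots being the inverse zeros of $L(\sigma_{\pi_i}\otimes\chi,t)$, and likewise for $E_i^\vee$;
\item $L_{ij}$, for $i\neq j$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lef}, the traces of the positive powers of $F$ lie in $\Lambda$. So (i) is the Cayley--Hamilton theorem. Part (ii), and part (iii) for $n_i\ne n_j$, follow from \eqref{CH} and Proposition \ref{RS}.

Suppose that $n_i=n_j$. By (i), there is a nonzero polynomial $P$ with $P(0)=0$ such that $\varphi=P(F)$ satisfies $\varphi\gamma_y=0$ and $\rho_v\varphi=0$. By Lemma \ref{split}, on each value of $N\otimes S^d$ the identity has the form $\delta h+h'\delta^*$. Composing with $\Sym^d\varphi$ on both sides gives $\Sym^d(\varphi^2)=0$. We conclude by \eqref{CH}.
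\end{proof}

\subsection{Moving the legs}

From now on $\pi$ is as in Theorem \ref{thm2} and $\sigma=\sigma_\pi$. Let $\phi\in M(\one)$ be a nonzero unramified cusp form in $\pi$. Put $C=M_\pi(\one)$, and let $\varepsilon:\one\to C$ be the image of $\phi$.

\begin{lem}\label{T}
There is $T\in\HH$ which acts on $M(\one)$ as a projector onto $\Lambda\phi$, on $M^{\cusp}$ as the projector onto $M_\pi$, and such that $T\boxtimes1$ is zero on $M^{\eis}\boxtimes M_\pi$. Consequently $\varepsilon\otimes M_\pi(W)$ is an isomorphism for all $W$.
\end{lem}

\begin{proof}
Write $M(\one)=\Lambda\phi\oplus C'$, where $C'$ is the orthogonal of $\phi$. By \cite[Prop.~1]{X1}, $C'$ is a finitely generated $\HH$-module. It has no nonzero quotient on which $\HH$ acts through $\pi$. Indeed, such a quotient would give a Hecke eigenfunction with the eigenvalues of $\bar\phi$ and not proportional to $\bar\phi$, contrary to \cite{JS} and multiplicity one. By Nakayama's lemma, some $T_1$ with $\pi(T_1)=1$ kills $C'$. It is the projector onto $M_\pi$ by Proposition \ref{aut}.

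By Proposition \ref{RS}(ii), $\tr(F\mid S^d)$ is zero on $M^{\eis}\boxtimes M_\pi$ for large $d$. By Lemma \ref{lef} it acts as $T_2\boxtimes1$ for some $T_2\in\HH$, where $\pi(T_2)$ is the coefficient of $t^d$ in $L(\sigma\otimes\sigma^\vee,t)$. This function has a pole, so we can choose $d$ with $\pi(T_2)\neq0$. Take $T=T_1T_2/\pi(T_2)$. The last assertion follows by inverting $T$ in the triangle $M^{\eis}(\one)\to M(\one)\to M^{\cusp}(\one)$ tensored with $M_\pi(W)$.
\end{proof}

\begin{lem}\label{inv}
In a pseudo-abelian rigid $\Lambda$-linear tensor category, let $V$ and $D$ have dimension $1$, with $D$ invertible. Let $\delta:D\to\Sym^nV$ be such that multiplication $D\otimes\Sym^dV\to\Sym^{d+n}V$ is an isomorphism for all large $d$. Then $V$ is invertible and $\delta$ is an isomorphism.
\end{lem}

\begin{proof}
Consider the graded ind-algebra $R=(\Sym V)[\delta^{-1}]$. Its part of degree zero is $\Sym^{jn}V\otimes D^{-j}$ for large $j$. This is a dualizable algebra of dimension $1$, so its trace form is a retraction of the unit. Extension of scalars to $R$ is therefore faithful.

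Over $R$ there is a tautological morphism $V\to\one$, and the composite of $\delta$ with its $n$-th power is invertible. So it splits, and $V=\one\oplus V'$ with $\dim V'=0$. Multiplication by $\delta$ is an isomorphism
\[D\otimes\bigoplus_{i\le d}\Sym^iV'\to\bigoplus_{i\le d+n}\Sym^iV'.\]
Its projection to the terms $i\le d$ is triangular with invertible diagonal, so it is also an isomorphism. Hence $\Sym^{d+1}V'=0$. Apply \eqref{CH} to the identity of $V'$. All $h_j$ with $j>0$ vanish, so $V'=0$. By faithfulness $\bigwedge^2V=0$. So $V$ is invertible, $\Sym^dV=V^{\otimes d}$, and $\delta$ is an isomorphism.
\end{proof}

\begin{prop}\label{mono}
After extending scalars to a finite extension of $k$, there are isomorphisms $M_\pi(W)\boxtimes M_\pi(W')\cong M_\pi(W\boxtimes W')$ for balanced $W,W'$. They are functorial, compatible with fusion, associative and commutative, with unit $\varepsilon$.
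\end{prop}

\begin{proof}
Extend scalars so that there are rational points $y\ne v$, and write $q$ for the size of the new field. We work in $\mc P(M_\pi\boxtimes\dots\boxtimes M_\pi)$.

\textbf{Step 1.} By Lemma \ref{alg} we can write $L_{12}=V\oplus V^\perp$, where $V=V_{12}$ is the sum of the generalized eigenspaces of $F$ for the eigenvalues of absolute value $q$. Since $\sigma$ is pure and geometrically irreducible, Lemma \ref{lef} gives $\tr(F^i\mid L_{12})=q^i+1-\sum_j\beta_j^i$ for $i\geq1$, with $|\beta_j|=q^{1/2}$. The projector onto $V$ can be written as a polynomial in $F$ which takes the value $1$ at $q$ and vanishes at $0,1$ and the $\beta_j$. So $\dim V=1$.

By purity of the Satake parameters, $\gamma_y$ lands in $V$ and $\rho_v$ kills $V$. Grade \eqref{cx} by the degree in $V^\perp$, which $\delta$ preserves and $\delta^*$ lowers by $n$. We see that $\delta:D\otimes\Sym^{d-n}V\to\Sym^dV$ is a direct summand of this complex. It is an isomorphism by Lemma \ref{split}. By Lemma \ref{inv}, $V$ is invertible and $\delta:D\to V^{\otimes n}$ is an isomorphism.

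\textbf{Step 2.} The Gysin morphism at a variable point, followed by the projection to $V$, gives a morphism over $X$
\[f_{12}:E_1\to V_{12}\tw1\otimes E_2.\]
Its determinant at $y$ is a nonzero multiple of $\delta$, so it is invertible. Consider $h=\det(f_{21}f_{12})$. It is a morphism from $\one$ to a constant invertible object $U$, hence by adjunction a morphism from the homological motive of $X$ to $U$. For a geometric point $x$, the difference $h_x-h_y$ thus factors through the cycle $[x]-[y]$, which is tensor nilpotent \cite{Vo}. So every $h_x$ is invertible, and so is $h$. The same holds for the other composite. Therefore $f_{12}$ is an isomorphism.

\textbf{Step 3.} For balanced $W$ the factors $V_{ij}$ cancel. So $f_{ij}$ induces an isomorphism $\theta_{ij}:W(E_i)\to W(E_j)$, functorial and multiplicative in $W$. By adjunction, $f_{23}f_{12}$ comes from a morphism $L_{13}\to V_{12}\otimes V_{23}\tw1$. This morphism commutes with $F$, so it factors through $V_{13}$. Thus $f_{23}f_{12}$ and $f_{13}$ differ by an isomorphism of invertible objects, and
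\[\theta_{23}\theta_{12}=\theta_{13}.\]

By Lemma \ref{T}, we may add or remove copies of $M_\pi$ carrying no legs. Adding a third copy, the cocycle relation gives $\theta_{21}\theta_{12}=1$. It also shows that the automorphism
\[M_\pi(W)\cong M_\pi(W)\otimes C\xrightarrow{\theta_{12}}C\otimes M_\pi(W)\cong M_\pi(W)\]
is idempotent, so it is the identity. We define the product to be $\theta_{21}:M_\pi(W)\boxtimes M_\pi(W')\to M_\pi(W\boxtimes W')\otimes C$. The cocycle relation gives associativity. The two identities just proved give commutativity and the unit axiom.
\end{proof}

\subsection{End of the proof}

\begin{lem}\label{unit}
The morphism $\varepsilon:\one\to C$ is an isomorphism.
\end{lem}

\begin{proof}
Take $k',v,\Lambda_0$ as in Proposition \ref{eis}, and enlarge $\Lambda_0$ so that it contains the Satake parameters of $\pi$ at $v$. By Lemma \ref{twist}, choose $\chi$ such that $L(\sigma\otimes\chi,t)$, which has degree $nc(\chi)$, is irreducible over $\Lambda_0$. Let $A$ and $\Sigma$ be as in Proposition \ref{eis}. By Lemma \ref{alg}, $\Frob$ is algebraic on $M^{\cusp}(A)$. Let $B\subset M_\pi(A)$ be the sum of the generalized eigenspaces for the eigenvalues outside $\Sigma$.

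\emph{The motive $B$ is compact.} By Proposition \ref{eis}, there is a morphism from a compact $P$ to $M^{\cusp}(A)$ whose cone has spectrum in $\Sigma$. So $\Frob$ is algebraic on $P$, and the morphism is an isomorphism on the parts outside $\Sigma$.

\emph{The motive $B$ is odd.} By Propositions \ref{mono} and \ref{RS}(iv), we have $\Sym^dM_\pi(A)=M_\pi(\Sym^dA)=0$ for large $d$.

\emph{The realization of $B$ is nonzero.} The $\ell$-adic cohomology sheaves $\mc H^j$ of $M(E\boxtimes E^\vee)$ are ind-lisse and carry an action of $\on{Weil}(X)^2$ \cite{X1,X2}. Apply the creation operator to $\phi$. The Hecke algebra acts through $\pi$ on the subrepresentation of $\mc H^0$ generated by this class. By \cite{VL}, the annihilation operator gives it the matrix coefficient $\tr\sigma(\gamma_1\gamma_2^{-1})$. So it has $\sigma\boxtimes\sigma^\vee$ as a quotient. Since $\chi$ is ramified, $R\Gamma(X_{\bar k},\chi\otimes-)$ is concentrated in degree $1$ on lisse sheaves. Hence $H^1(X_{\bar k},\chi\otimes\sigma)\otimes\sigma_v^\vee$ is a subquotient of the cohomology of $M(A)$, with Hecke eigenvalues $\pi$. Its Frobenius eigenvalues have degree $nc(\chi)$ over $\Lambda_0$, so they lie outside $\Sigma$. They do not occur in $M^{\eis}(A)$, so they occur in $B$.

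Thus $B$ is dualizable and $\dim B<0$. So $\one$ is a summand of $B\otimes B^\vee$. By Lemma \ref{T}, $\varepsilon\otimes B$ is an isomorphism, and therefore so is $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemmas \ref{T} and \ref{unit}, $T$ is zero on $M^{\eis}$. So $T^2(T-1)=0$ on $M(W)$, and the summand where $T=1$ maps isomorphically onto $M_\pi(W)$. This gives the decomposition.

After a finite extension of scalars, Proposition \ref{mono}, fusion and Lemma \ref{unit} make $M_\pi$ a tensor functor from balanced representations of $GL_n^I$ to $\DM(X^I)$. So $M_\pi(W)$ is dualizable, with dual $M_\pi(W^\vee)$, and it is killed by $\bigwedge^{\dim W+1}$. In particular it is compact. It is therefore a summand of the motive with compact support of an open substack of finite type of a stack of shtukas, so it has weights $\le0$. The same holds for its dual, and $X^I$ is smooth. So it has weight $0$. All these properties descend to $k$.

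The realization is lisse and lies in even degrees. By monoidality and \ref{hecke}, it has the Frobenius traces of $W(\sigma)$. As it is pure of weight zero, it lies in degree $0$. For $W=E\boxtimes E^\vee$ it is $\sigma\boxtimes\sigma^\vee$, by Chebotarev's theorem. For general $W$ it is then semisimple by monoidality, hence equal to $W(\sigma)$.
\end{proof}

\section{The Rankin--Selberg identity}

In this section we prove Propositions \ref{RS} and \ref{aut}. Dualizing bundles exchanges $E$ and $E^\vee$ up to a twist, and preserves cuspidal and Eisenstein objects. So we may take $L=\int_XE_1\otimes E_2$, assume $n\ge m$, and put the cuspidal factor of (ii) first. We write $\Omega^i$ for the tensor powers of the canonical bundle.

\subsection{Commutation relations}

\para Let $B^j=B_n^j$ be the stack of pairs $(\mc E,s)$, where $\mc E$ is a bundle of rank $n$ and degree $n(n-1)(g-1)+j$, and $s:\Omega^{n-1}\to\mc E$ is nonzero. It is open in a vector bundle stack over $\Coh_{n-1}$, so it is smooth, and $\dim B^{j+1}=\dim B^j+1$. The kernels $E^{\boxtimes d}$ act on $B=\coprod B^j$ by keeping $s$, compatibly with pullback from $\Bun_n$. For $\mc G$ on $B\times B$ put
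\[\ev_j\mc G=\int_{b\in B^j}\mc G(b,b)\tw{j(1-n)}.\]
Let $Z^j$ classify $(\mc E,s)\in B^j$ and $\mc E\subset_x\mc E'$. It is a $\mathbb P^{n-1}$-bundle over $B^j\times X$, and it is projective of relative dimension $n-1$ over $B^{j+1}$. Put $Y^j=Z^j\times_{B^j\times X}Z^j$, so that $\ev_jL\mc G\approx\int_{Y^j}\mc G$. The diagonal $Z^j\subset Y^j$ defines morphisms
\[r_j:\ev_jL\to\ev_{j+1},\qquad\partial_j:\ev_{j+1}\to\ev_jL.\]
We multiply the second by $(-1)^{n-1}$. For $n=1$, they are direct and inverse image along $X^{(j)}\times X\to X^{(j+1)}$. Let $\tau$ be the symmetry of $L^2$.

\begin{lem}\label{weyl}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $r_j\partial_j=j+1$.
\item The composites $r_{j+1}(r_jL)$ and $(\partial_jL)\partial_{j+1}$ are invariant under $\tau$.
\item $\partial_jr_j=1+(r_{j-1}L)\,\tau\,(\partial_{j-1}L)$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove these as identities of cycles.

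(i) By the self-intersection formula, the composite is the degree, on a fibre of $Z^j\to B^{j+1}$, of the top Chern class of the conormal bundle of $Z^j$ in $Y^j$. Let $\mathbb P\to X$ be the bundle of quotient lines of $\mc E'$. Let $h$ be its hyperplane class, $\mc T$ its relative tangent bundle, and $\kappa=c_1(\Omega)$. The fibre is the zero divisor of $s$ in $\mathbb P$, of class $h-(n-1)\kappa$. The conormal bundle is $\mc T\otimes\Omega$. The degree is
\[\int_{\mathbb P}\big(h-(n-1)\kappa\big)\big(c_{n-1}(\mc T)+\kappa\,c_{n-2}(\mc T)\big)=\deg\mc E'+\Big(\tbinom n2-n(n-1)\Big)(2g-2)=j+1.\]

(ii) We compare two cycles of dimension $\dim B^j+2n$ on the stack of diagrams $\mc E\subset_x\mc E_1,\mc E_2\subset_{x'}\mc E'$. They agree over $x\ne x'$. Over $x=x'$, either $\mc E_1=\mc E_2$ or $\mc E'/\mc E$ is semisimple. Both loci have dimension at most $\dim B^j+2n-1$.

(iii) The two composites are cycles of dimension $\dim Y^j$ on the stack of pairs of points $(\mc E\subset_x\mc E_1,\mc E_2)$ and $(\mc E'\subset_{x'}\mc E_1,\mc E_2)$ of $Y^j$ with the same generic fibre. If $\mc E\ne\mc E'$, then $\mc E_1=\mc E+\mc E'=\mc E_2$. So this stack is the union of the diagonal and of $Z^j\times_{B^{j+1}}Z^j$. Over $x\neq x'$ the intersections are transversal, and both cycles are $(-1)^{n-1}$ times the class of $Z^j\times_{B^{j+1}}Z^j$.

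For $n\ge2$, the locus $x=x'$ in $Z^j\times_{B^{j+1}}Z^j$ has dimension $\dim B^{j+1}+2n-3$ where $s(x)\neq0$ in $\mc E_1$, and $\dim B^{j+1}+n-1$ where $s(x)=0$. Both are less than $\dim Y^j=\dim B^{j+1}+2n-2$. For $n=1$ this locus is the diagonal. So the difference of the two composites is a multiple $\lambda$ of the diagonal. Composing with $r_j$ and using (i) and (ii), we get $(j+1)r_j=\lambda r_j+jr_j$. Hence $\lambda=1$.
\end{proof}

\subsection{Whittaker coefficients}

\para We recall Laumon's construction \cite{La}. Let $C_m$ be the stack of injections $\Omega^{m-1}\to\mc M$, with $\mc M$ coherent of rank $m$. It contains $B_m$ as an open substack, and we index its components by $j$ in the same way. The stack $C_{m+1}$ is a vector bundle stack over $\Coh_m$. Its dual is the stack $\overline C_m\supset C_m$ of all maps $t:\Omega^{m-1}\to\mc M$.

Fix a nontrivial additive character $\psi$. Its Artin--Schreier motive defines a Fourier transform from $C_{m+1}$ to $\overline C_m$. The inversion and Plancherel formulas hold up to twists, as they follow formally from $\int_{\mathbb A^1}\psi=0$ and a local presentation by two vector bundles. For $\mc F$ on $B_n$, let $\Phi_n\mc F$ be its extension by zero to $C_n$. Let $\Phi_m\mc F$ be the restriction to $C_m$ of the Fourier transform of $\Phi_{m+1}\mc F$. The stack $C_1^j$ is empty for $j<0$ and is a point for $j=0$. Let $\Wh\mc F$ be the value of $\Phi_1\mc F$ at this point. Define $\Wh^-$ in the same way with $\psi^{-1}$. We pull back objects from $\Bun_n$ to $B_n$ without changing notation.

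\begin{lem}\label{clean}
If $\mc F$ is cuspidal on $\Bun_n$ and $1\le m<n$, then the Fourier transform of $\Phi_{m+1}\mc F$ vanishes outside $C_m$.
\end{lem}

\begin{proof}
Suppose that $t$ lands in the torsion $\mc T$ of $\mc M$. The stalk at $(\mc M,t)$ is an integral over flags $\mc E_1\subset\dots\subset\mc E_{n-m}\subset\mc E$ with graded pieces $\Omega^{n-1},\dots,\Omega^m,\mc M$. Fix the preimage $\mc A\subset\mc E$ of $\mc T$, together with its flag. This fixes the Artin--Schreier factor. The remaining choices form an affine fibration over the stack of extensions of $\mc M/\mc T$ by $\mc A$. The integral over them is a twist of $\CT\mc F(\mc A,\mc M/\mc T)=0$.
\end{proof}

\begin{prop}\label{unfold}
Let $\mc G$ on $\Bun_n\times B_n$ be cuspidal in the first variable. Then $\ev_0\mc G\approx(\Wh\boxtimes\Wh^-)\mc G$, and the iterate $r^d$ induces an isomorphism
\[\ev_0S^d\mc G\cong\ev_d\mc G.\]
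Under these isomorphisms, $r$ is the multiplication of $\Sym L$ and $\partial$ is its universal derivation.
\end{prop}

\begin{proof}
By Plancherel's formula and Lemma \ref{clean}, $\ev_j\mc G$ is an integral over $C_1^j$. This gives the first assertion, and also $\ev_{-1}L^i\mc G=0$ for all $i$. By Lemma \ref{weyl}(iii) and induction, $\partial r^d$ on $\ev_0L^d\mc G$ is the composite of $r^{d-1}L$ with the sum of the $d$ cycles moving one factor to the last place. So $\partial^dr^d$ is the sum of all elements of $\Sg_d$. On the other hand $r^d\partial^d=d!$, by Lemma \ref{weyl}(i). The remaining assertions follow.
\end{proof}

\begin{cor}\label{cons}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A cuspidal object killed by all $\Wh\circ H_W$ is zero.
\item Let $\mc F^\bullet$ be a finite complex of cuspidal objects. If all the complexes $\Wh H_W\Av\mc F^\bullet$ are split exact, so is $\Av\mc F^\bullet$.
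\end{enumerate}
The same holds in two variables, with $\Wh\boxtimes\Wh^-$.
\end{cor}

\begin{proof}
Apply Proposition \ref{unfold} to the product of a cuspidal $\mc F$ with the identity kernel of $B$. We find that the pullback of $\mc F$ to $B^d$ is naturally a summand of $\int_{X^d}\Wh(E^{\boxtimes d}\mc F)\otimes P_d$, for a fixed $P_d$ on $X^d\times B^d$. We treat one degree at a time, and we can make $d$ large by tensoring with a line bundle. Let $\overline{\Bun}_n$ be the quotient of $\Bun_n$ by $B\mathbb G_m$. By Lemma \ref{HCT}(ii), over the support of cuspidal objects $B^d\to\overline{\Bun}_n$ is then a bundle of nonempty projective spaces. This gives (i). The complex $\Av\mc F^\bullet$ is pulled back from $\overline{\Bun}_n$, and any object there is naturally a summand of the direct image of its pullback to a projective bundle. This gives (ii). In two variables, apply the argument twice.
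\end{proof}

\subsection{Proof of Proposition \ref{RS}}

\begin{proof}[Proof of (iii)]
By Corollary \ref{cons}(ii), and replacing $\mc G$ by $H_W\mc G$, it is enough to treat the image of the complex under $\ev_0$. The map $\mc E\mapsto\mc E(y)$ identifies $B^{d-n}$ with the locus $s(y)=0$ in $B^d$. So, by Proposition \ref{unfold} and Lemma \ref{satake}(i), the four terms are twists of the integrals of $\Av\mc G$ over $B^d$ and over its three substacks where $s$ vanishes at $y$, at $v$, or at both.

The morphism $\delta$ becomes the composite of $D\to L^n$ with $r^n$. Let $P$ be the smooth variety of chains of $n$ modifications at $y$ of a given bundle $\mc E$, and let $Fl\subset P$ be the flag variety of $\mc E(y)/\mc E$. The first morphism is given by $Fl\times Fl\subset P\times P$, and the second by the diagonal. So the composite is the Gysin morphism of $\{s(y)=0\}$ multiplied by the self-intersection of $Fl$ in $P$. This number is $\pm n!$, as the normal bundle is the cotangent bundle. By transposition, $\delta^*$ is a nonzero multiple of restriction to $\{s(v)=0\}$.

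For $d$ large, over the cuspidal support, $B^d\to\overline{\Bun}_n$ is a $\mathbb P^{N-1}$-bundle. The conditions at $y$ and $v$ define transversal linear subbundles of codimension $n$. The relative motives of these four bundles are sums of objects $\one\tw{-i}$, by means of the rational hyperplane class $h$. The differentials are triangular with respect to $i$. Their diagonal part is, up to nonzero scalars, the exact sequence
\[0\to\Lambda[h]/h^{N-n}\xrightarrow{(h^n,1)}\Lambda[h]/h^N\oplus\Lambda[h]/h^{N-2n}\xrightarrow{(1,-h^n)}\Lambda[h]/h^{N-n}\to0.\]
So the complex of relative motives is split exact. Since $\Av\mc G$ is pulled back from $\overline{\Bun}_n\times\overline{\Bun}_n$, the projection formula concludes.
\end{proof}

\begin{proof}[Proof of (i) and (ii)]
Let $\Psi:\DM(B_m)\to\DM(B_n)$ be the transpose of $\mc F\mapsto\Phi_m\mc F|_{B_m}$. By Fourier inversion, $\Wh^-\Psi\approx\Wh^-$.

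We claim that $E^{\boxtimes d}\Psi\approx\Psi E^{\boxtimes d}$, equivariantly under $\Sg_d$. It is enough to treat $n=m+1$. Then $\Psi\mc F$ is supported on the $(\mc E,s)$ such that $\mc M=\mc E/\Omega^m$ is a bundle. There it equals $\int_t\mc F(\mc M,t)\otimes\psi(t^*\mc E)$. Consider the inclusions $\mc E\subset\mc E'$ of colength $d$ such that $\mc M'=\mc E'/\Omega^m$ is a bundle. Over the stack of inclusions $\mc M\subset\mc M'$ they form a torsor under $\on{Ext}^1(\mc T,\Omega^m)$, where $\mc T=\mc M'/\mc M=\mc E'/\mc E$. Integrating $\psi(t^*\mc E')$ over this torsor imposes that $t:\Omega^{m-1}\to\mc M'$ lands in $\mc M$. The kernel $E^{\boxtimes d}$, with its action of $\Sg_d$, is pulled back from the stack of the $\mc T$. This proves the claim.

Let $\mc G$ on $\Bun_n\times\Bun_m$ be cuspidal in the first variable. By the claim and Proposition \ref{unfold},
\begin{equation}\label{nm}
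(\Wh\boxtimes\Wh^-)S^d\mc G\approx\int_{b\in B_m^d}(\Phi_m\mc G)(b,b).
\end{equation}
If $m<n$, Lemma \ref{clean} allows us to add the locus $t=0$ to the integral. Integrating over $t$ then restricts $\Phi_{m+1}\mc G$ to the split extensions $\Omega^m\oplus\mc M$. Only bundles $\mc E$ having $\Omega^m$ as a quotient contribute. So \eqref{nm} vanishes for $d$ large, by Lemma \ref{HCT}(ii). If $m=n$ and $\mc G=\mc F\boxtimes\mc F'$ with $\mc F'$ Eisenstein, then for $d$ large $B^d$ is a punctured vector bundle over the support of $\mc F$. So \eqref{nm} is built from $\int_{\Bun_n}\mc F\otimes\mc F'$. This is zero, since $\CT$ is the transpose of $\Eis$.

We now show by induction on $m$ that $S^d\mc G=0$ in both cases, for all $d$ beyond a bound independent of $\mc G$. By Lemma \ref{HCT}(i), a constant term of $S^d\mc G$ in the second variable is built from the objects $\Sym^iL_{12}\,\Sym^{d-i}L_{13}\,\CT\mc G$. These vanish for $d$ large, by induction. So $S^d\mc G$ is cuspidal. We conclude by Corollary \ref{cons}(i) and the vanishing of \eqref{nm} for all $H_W\mc G$.
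\end{proof}

\begin{proof}[Proof of (iv)]
We treat $E$, the case of $E^\vee$ being dual. Let $R$ be the set of zeros and poles of the function $f$ defining $\chi$. By Lemma \ref{satake}(ii), the stalk of the kernel at $(\mc E,\mc E')$ is an integral over the maps $\varphi:\mc E\to\mc E'$ which are invertible along $R$. The integrand is the Kummer motive of $f(\on{div}\det\varphi)$. By Weil reciprocity, this function is a constant multiple of $\prod_{x\in R}\det\varphi(x)^{\on{ord}_xf}$. We may assume that $\mc E$ and $\mc E'$ both lie in the cuspidal support. For $d$ large, restriction of $\varphi$ to $R$ is then an affine fibration over $GL_n^R$. The integral over $GL_n$ of a nontrivial Kummer motive of the determinant is zero.
\end{proof}

\subsection{Proof of Proposition \ref{aut}}

We treat one factor $GL_n$ of $G$ at a time, and write $k$ for $k'$. Let $\HH'$ be the image of its Hecke algebra $\HH$ in the endomorphisms of the system.

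Let $\varphi$ be the Fourier--Whittaker series of Shalika and Piatetski-Shapiro for the universal Satake parameters. It is an $\HH$-valued function on bundles with a nonzero meromorphic map from $\Omega^{n-1}$. It is cuspidal, it is an eigenfunction for the tautological character of $\HH$, and its first Whittaker coefficient is a nonzero constant \cite[\S2]{FGKV}. By the main theorem of \cite{FGKV}, its restriction to $B^d(k)$ is, up to a nonzero constant, the trace function of Laumon's construction. The proof given there is a local identity, valid for arbitrary Satake parameters. By Lemma \ref{lef}, this means the following. Let $\mc F$ be the direct image with compact support on $B^d$ of a constructible motive on a scheme $Y$ of finite type, with trace function $f$. Then the symbol
\[A=\Big(\int_{X^d}\Wh^-(E^{\boxtimes d}\mc F)\otimes E^{\boxtimes d}\Big)^{\Sg_d}\]
satisfies $\tr(F\mid A)=\sum_{y\in Y(k)}f(y)\varphi(y)$, up to a nonzero constant.

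Let $s,s'$ be linearly independent maps $\Omega^{n-1}\to\mc E$. Take $Y=\mathbb A^1$, mapped to $B^d$ by $t\mapsto(\mc E,s+t(s'-s))$, with the motive $\psi(\lambda t)$ for $\lambda\ne0$. For every cuspidal $\mc G$, Proposition \ref{unfold} gives
\[\Wh(A\mc G)\approx\ev_d(\mc G\boxtimes\mc F)\approx\mc G(\mc E)\otimes\textstyle\int_{\mathbb A^1}\psi(\lambda t)=0.\]
By Corollary \ref{cons}(i), $A$ kills cuspidal objects. So $\sum_t\psi(\lambda t)\varphi(\mc E,s+t(s'-s))=0$ in $\HH'$ for all $\lambda\neq0$. Hence $\varphi(\mc E,s)=\varphi(\mc E,s')$ in $\HH'$. This is also true for proportional $s,s'$, since the two pairs are then isomorphic. Using the central character, it extends to meromorphic maps.

So the image of $\varphi$ is a cusp form on $\Bun_n(k)$ with values in $\HH'$. It is invariant under $\Xi$, because on $\Bun_G/\Xi^s$ the kernel $\det E$ at the divisor $a$ is a twist of the identity. An element of $\HH$ which kills all cusp forms therefore kills this image. Taking the first Whittaker coefficient, we see that it is zero in $\HH'$. \qed

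\section{The Eisenstein part}

The goal of this section is Proposition \ref{eis}.

\subsection{Chains}

\para Consider the stacks $\prod_i\Bun_{n_i}$ for all compositions $(n_i)$ of $n$. A \emph{Hecke letter} is one of the kernels $L_{ij}$ with $i\ne j$, $\int_X\chi\otimes E_i$, or $E_{i,v}^\vee$. Here $\chi$ and $v$ may be replaced by their conjugates over $k$. A \emph{chain} is a composite of Hecke letters, permutations of factors, and functors $\Eis$ and $\CT$ on adjacent factors. Its \emph{type} is the pair of the numbers of letters of the second and third kinds. Its \emph{width} is the largest number of factors of a stack through which it passes. A chain is \emph{normal} if it has the form $\Eis\circ H\circ w\circ\CT$, where $\Eis$ and $\CT$ are iterated, $w$ is a permutation and $H$ is a product of Hecke letters.

\begin{lem}\label{normal}
Every chain is built from normal chains of the same type and of at least the same width.
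\end{lem}

Let $U_n\subset\Bun_n$ be the open substack of the $\mc E$ all of whose subbundles of rank $r$ have degree at most $r\mu(\mc E)+gr(n-r)$. It is of finite type in each degree. We view $\one_{U_n}$ as a kernel supported on the diagonal.

\begin{lem}\label{trunc}
The cone of the morphism from $\one_{U_n}$ to the identity kernel is built from chains of type $(0,0)$ and width at least $2$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{eis} admitting Lemmas \ref{normal} and \ref{trunc}]
Choose $k'$ of degree divisible by $n!$, containing $\mu_\nu$, and such that $X(k')$ has two points. Let $v$ be one of them. As the composition and $w$ vary, the systems $M_w^{\cusp}$ over $k'$ have finitely many eigensystems in total. Let $\Lambda_0$ contain $\sqrt q$, $\mu_\nu$, the Hecke eigenvalues of these eigensystems, and the roots of the polynomials of Lemma \ref{alg} for all $L_{ij}$ and for $E_i^\vee$ at the conjugates of $v$.

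We show, by descending induction on $s\geq2$, that the trace of a chain of type $(1,1)$ and width $s$, from a stack to itself, has spectrum in $\Sigma$. By \eqref{rot} we may assume that this stack has $s$ factors. By Lemma \ref{normal} and induction, we may assume that the chain is $H\circ w$. By \ref{proj}, $(H\circ w)^{\eis}$ is built from chains of greater width. It remains to treat $\Tr((H\circ w)^{\cusp})$. The contribution of each connected component is a summand of $M_w^{\cusp}(H)$. There $\Frob$ is the product of the commuting operators $F$ of the letters of $H$. By Lemma \ref{alg}, each eigenvalue is the product of an element of $\Lambda_0$ and an inverse zero of some $L(\sigma_{\pi_i}\otimes\chi,t)$. This is a polynomial over $\Lambda_0$ of degree $n_ic(\chi)\le(n-1)c(\chi)$. So the eigenvalue lies in $\Sigma$.

By \ref{proj}, $M^{\eis}(A)$ is built from such traces. By Lemma \ref{trunc}, so is the cone of $\Tr(\one_{U_n}\circ A)\to M(A)$. The source of this morphism is compact. Indeed, it is the integral of a constructible motive over a stack of shtukas of finite type, which is locally the quotient of a scheme by a finite group.
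\end{proof}

\subsection{Proof of Lemma \ref{normal}}

\para\label{green} We use the geometry behind Green's formula \cite{Gr}. The kernel $\CT\circ\Eis$ is given by the stack of sheaves $\mc E$ with two exact sequences $\mc A\to\mc E\to\mc B$ and $\mc C\to\mc E\to\mc D$. Put $\mc I=\mc A\cap\mc C$ and $\mc Q=\mc E/(\mc A+\mc C)$. We get four short exact sequences
\[\mc I\to\mc A\to\mc A',\qquad\mc I\to\mc C\to\mc C',\qquad\mc C'\to\mc B\to\mc Q,\qquad\mc A'\to\mc D\to\mc Q.\]
Since $\on{Ext}^2$ vanishes on a curve, the sheaves $\mc E$ inducing four given sequences form a torsor under the stack of extensions of $\mc Q$ by $\mc I$. For torsion sheaves we stratify by the length of $\mc I$. We find that $\CT\circ\Eis$ is built from kernels $(\Eis\boxtimes\Eis)\circ w\circ(\CT\boxtimes\CT)$, where some factors may be absent.

For vector bundles we stratify first by the rank of $\mc I$, then by the length $t$ of the torsion $\mc T$ of $\mc Q$. On each stratum the degrees are locally constant. Let $\mc A''\subset\mc D$ and $\mc C''\subset\mc B$ be the saturations of $\mc A'$ and $\mc C'$. Up to an affine fibration, an isomorphism $\mc B/\mc C'\cong\mc D/\mc A'$ is a pair of isomorphisms, of the torsion parts and of the quotients by torsion. So $\CT\circ\Eis$ is built from kernels
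\begin{equation}\label{greenf}
(\Eis\boxtimes\Eis)\circ J_t\circ w\circ(\CT\boxtimes\CT).
\end{equation}
Here $J_t$ goes from $(\mc A',\mc C'')$ to $(\mc A'',\mc C')$. It is given by the stack of inclusions $\mc A'\subset\mc A''$ and $\mc C'\subset\mc C''$ of colength $t$, together with an isomorphism of their cokernels.

\para\label{reorder} Suppose we know that $J_t$ is built from the $t$-th power of a letter $L_{ij}$. Then Lemma \ref{normal} follows. Indeed, by Lemma \ref{HCT}(i), Hecke letters can be moved across $\CT$ and $\Eis$ towards the finer composition. So it is enough to put in normal form a composite $\CT\circ\Eis$ of iterated functors through one factor $\Bun_m$. Apply \eqref{greenf} to the two innermost functors. The result passes only through factors of rank less than $m$, and we conclude by induction on $m$. To control the width, cut the chain at a widest stack and put the two halves in normal form first. Their middle compositions refine the one at the cut, and the remaining moves only refine them further.

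The same argument applies to torsion sheaves, unconditionally and without Hecke letters. It remains to prove the supposition on $J_t$.

\begin{lem}\label{tors}
For $t\ge2$, every cuspidal object $\mc F$ on $\Coh_0^t$ is zero.
\end{lem}

\begin{proof}
Work over a geometric point of $X^{(t)}$ and of the parameters. If the divisor has two distinct points, every stalk of $\mc F$ is a stalk of a constant term. Otherwise the fibre is $\mc N/GL_t$, where $\mc N$ is the nilpotent cone. For a proper parabolic $P$ with nilradical $\mathfrak n_P$, the integral of $\mc F$ over $\mathfrak n_P/P$ is an integral of a constant term, so it is zero.

We show by induction on the orbit $O$ that $\mc F|_O=0$. Write $O/GL_t=BH$. The group $H$ is an extension of a product of general linear groups by a connected unipotent group. So the direct image of $\one$ from the point to $BH$ is built from $\one$, and it is enough to show that $\int_{BH}\mc F=0$. If $O=0$, this integral is a twist of a summand of the integral over $\mathfrak n_P/P$ for $P$ a Borel subgroup, because the zero section of $T^*Fl$ has self-intersection $\pm t!$. If $O\ne0$, there is a proper $P$ such that $T^*(GL_t/P)\to\mc N$ has image $\overline O$ and is bijective over $O$. By induction $\mc F$ vanishes on $\overline O\smallsetminus O$, and the result follows.
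\end{proof}

By Lemma \ref{tors} and \ref{proj}, the identity kernel of $\Coh_0^t$ is built from composites of $\Eis$, $\CT$ and permutations passing through $(\Coh_0^1)^t$. By \ref{reorder}, it is built from kernels $\Eis\circ w\circ\CT$ through this stack. Now $J_t$ is a fibre product over $\Coh_0^t$. Replace the diagonal in this fibre product by one of these kernels. We get the stack of the two inclusions, with complete flags in both cokernels and isomorphisms between their graded pieces, matched by $w$. Since $\Coh_0^1=X\times B\mathbb G_m$, it is a $\mathbb G_m^t$-torsor over the stack in which only the supports are matched. By the commutativity in Lemma \ref{satake}, the latter stack defines a twist of $L_{ij}^t$. So $J_t$ is built from $L_{ij}^t$. \qed

\subsection{Proof of Lemma \ref{trunc}}

We use a coarsening of the Harder--Narasimhan stratification whose boundary strata are affine fibrations over their Levi quotients. The use of such strata to obtain finiteness for shtukas follows Xue \cite[\S2]{X1}.

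Subtract $gr(n-r)$ from the Harder--Narasimhan polygon of $\mc E$, and take the least concave majorant. Its vertices lie over vertices of the original polygon, so they define a filtration of $\mc E$. This is the unique filtration whose graded pieces $\mc A_i$ lie in $U_{n_i}$ and satisfy
\[\mu(\mc A_i)-\mu(\mc A_{i+1})>g(n_i+n_{i+1}).\]
In each degree, the locus where the majorant is bounded by a given one is open and contains finitely many strata. The open stratum is $U_n$.

On any other stratum, $\mu_{\min}(\mc A_i)-\mu_{\max}(\mc A_{i+1})>2g$, so all the extensions split. Up to a universal homeomorphism, the stratum is therefore the classifying stack of a unipotent group over a component of $\prod U_{n_i}$. Its kernel is a twist of the corresponding summand of $\Eis\circ(\boxtimes_i\one_{U_{n_i}})\circ\CT$. By induction on $n$, each $\one_{U_{n_i}}$ is built from chains of type $(0,0)$. \qed

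\section{Proof of Theorem \ref{thm1}}

\subsection{Proof of Lemma \ref{twist}}

We compute a monodromy group by moments, as in \cite{Ka}, and deduce irreducibility, as in \cite{Ch}. Let $\Lambda_0$ contain $\mu_\nu$ and the coefficients of the local factors of the $\sigma_i$. By \cite{LL} the statement does not depend on $\ell$, so we may assume that $\Lambda_0\subset\mathbb Q_\ell$. Enlarge $k'$ so that it contains $\mu_\nu$ and there is a rational point $x_0$ outside the prescribed set. We include in this set the ramification of the $\sigma_i$.

Let $N$ be large and prime to $\nu$, and let $f$ vary in the affine space $H^0(X,\mc O(Nx_0))$. On a dense open subset $U$, the function $f$ has a pole of order $N$ and simple zeros outside the prescribed set. Shrinking $U$, the groups $H^1(X_{\bar k},\sigma_i\otimes\chi_f)$ form lisse sheaves $\mc G_i$, pure of weight one \cite{De}, of ranks $d_i\ge5$. Here $\sigma_i$ denotes the middle extension.

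Let $t_i$ be the trace function of $\sigma_i$ over $\mathbb F_Q$, and put $S_i(f)=\sum_{x\ne x_0}t_i(x)\chi(f(x))$. The values of $f$ at any eight points are independent and uniform, and $\nu\geq5$. Also $\sum_xt_i\bar t_j=\delta_{ij}Q+O(\sqrt Q)$. So, as $Q\to\infty$, the mean of $|S_i|^8$ is asymptotic to $24Q^4$. For $i\neq j$, the mean of $|S_i|^2|S_j|^2$ is asymptotic to $Q^2$. Since $\sigma_i$ is geometrically irreducible of rank at least $2$, we have $S_i(f)=O(\sqrt Q)$ for all $f$. So the same estimates hold over $U$.

By the first estimate, the geometric endomorphism algebra of $\mc G_i^{\otimes4}$ has dimension $24$. A closed subgroup of $GL_d$, $d\geq5$, with reductive identity component and with this property contains $SL_d$ \cite[Thm.~1.4]{GT}. By the second estimate, the adjoint representations of $\mc G_i$ and $\mc G_j$ are geometrically nonisomorphic. By Goursat's lemma, the geometric monodromy group of $\bigoplus\mc G_i$ contains $\prod SL_{d_i}$.

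The traces lie in $\mathbb Q_\ell$. So the image of $\pi_1(U)$ in $GL(\mc G_i)$ spans a central simple $\mathbb Q_\ell$-algebra $D_i$ of degree $d_i$. The image in $\prod D_i^\times$ is a compact $\ell$-adic Lie group. Its derived Lie algebra is that of its Zariski closure, so it contains an open subgroup of $\prod SL_1(D_i)$. Each $D_i$ contains an unramified field extension of degree $d_i$, and this field has generators of norm one arbitrarily close to $1$. So the elements whose reduced characteristic polynomials are irreducible and pairwise distinct form a nonempty open subset of the image, stable under conjugation. By Chebotarev's theorem, it contains the Frobenius of a closed point $f\in U$. We take $\chi=\chi_f$. \qed

\subsection{Construction of the motive}

\para Direct image along a finite separable extension preserves even Chow motives. If $\sigma$ is induced, the inducing representation again satisfies the hypotheses of the theorem. So, by induction on $n$, we may assume that $\sigma$ is not induced from a proper open subgroup. We may also assume that its image is infinite, since otherwise $M_\sigma$ is an Artin motive.

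Choose a finite Galois extension $K'/K$ with constant field $k$ over which $\sigma$ is unramified everywhere. One can take the splitting field of a polynomial of large prime degree, chosen by approximation as follows. At each ramified place, its splitting field kills the inertia. At one more place it is Eisenstein, and at another it is the product of an Eisenstein quadratic and of distinct linear factors. Its geometric Galois group is then the full symmetric group, so the constant field is $k$. Let $\Gamma$ be the Galois group and $X'$ the curve of $K'$.

By Clifford theory, the restriction of $\sigma$ to any closed normal subgroup is isotypic. So $\sigma|_{K'}$ is a multiple of a geometrically irreducible local system $\tau$ on $X'$. Its determinant has finite order and its rank is at least $2$. Let $\sigma_1=\sigma,\dots,\sigma_t$ be the distinct constituents of $\on{Ind}_{K'}^K\tau$. The endomorphism algebra of this representation is a twisted group algebra of $\Gamma$, and it does not grow over $\bar k$. So the $\sigma_i$ are geometrically irreducible and pairwise geometrically nonisomorphic.

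\para Apply Theorem \ref{thm2} on $X'$ to the representation $\pi$ attached to $\tau$, with a sufficiently divisible $\Gamma$-invariant divisor $a$. Put $P=M_\pi(E\boxtimes E^\vee)$. By transport of structure, $P$ is equivariant under the diagonal action of $\Gamma$ on $X'\times X'$. This action commutes with the partial Frobenius $F_2$ of the second leg. The realization $\tau\boxtimes\tau^\vee$ is irreducible. So on it the action of $\Gamma$ is the natural one up to a character, and $F_2$ is the natural one up to a scalar.

Apply Lemma \ref{twist} to the $\sigma_i^\vee$, with $\chi$ unramified at the branch points of $X'\to X$. Let $k''$ be the field of definition of $\chi$, and let $\mc A$ be the direct image of $\chi$ from $X_{k''}$ to $X$. Put
\[P_1=\int_{x'\in X'}\mc A(x')\otimes P(\,\cdot\,,x').\]
This is a $\Gamma$-equivariant Chow motive over $X'$. It is odd, by Propositions \ref{mono} and \ref{RS}(iv). The automorphism $F_2$ of $P_1$ is algebraic, by Lemma \ref{alg}(ii). The generic fibre of $P_1$ descends to an odd Chow motive $P_2$ over $K$.

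We have $\on{Ind}\tau=\bigoplus\sigma_i\otimes\rho_i$, where the $\rho_i$ are the simple modules of the twisted group algebra. So the realization of $P_2$ is
\[\bigoplus_i\sigma_i\otimes H^1(X_{\bar k},\sigma_{i'}^\vee\otimes\mc A)[-1],\]
where $i\mapsto i'$ is the permutation given by twisting by a character of $\Gamma$. Up to a scalar, $F_2$ acts as Frobenius on the second factors. The eigenvalues of this Frobenius are the $[k'':k]$-th roots of the inverse zeros of the $L(\sigma_i^\vee\otimes\chi,t)$. They are all distinct, by the choice of $\chi$. So a generalized eigenspace $P_3$ of $F_2$ has realization $\sigma\otimes\alpha^{\deg}[-1]$, for a Weil $q$-number $\alpha$ of weight one.

By Honda--Tate theory \cite[\S2]{Mi}, $\alpha$ is a Frobenius eigenvalue of a twist of the motive of an abelian variety over $k$. With coefficients in $\Lambda$ this motive is a sum of invertible motives, because the variety has complex multiplication. So there is an odd invertible Chow motive $\Lambda_\alpha$ over $k$ with Frobenius $\alpha$. Put
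\[M_\sigma=P_3\otimes\Lambda_\alpha^{-1}.\]
It is an even Chow motive with realization $\sigma$. Its dimension is $n$, so $\bigwedge^{n+1}M_\sigma=0$.

Finally, an object of weight zero over $K$ is a summand of a twist of the motive of a smooth projective variety over some $K^{1/q^r}$ \cite{Bo}. Frobenius identifies this field with $K$ without changing the Galois representation. So the variety and the projector can be taken over $K$. \qed

\end{document}
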